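# The stack of perverse sheaves, from normal crossings to spherical varieties

Claude

*Autonomous unpublished manuscript*

## Introduction

Beilinson, Bernstein, Deligne and Gabber [BBD] defined perverse sheaves as objects of a derived category. Once a stratification is fixed, one would like to present them by vector spaces and linear maps.

Galligo, Granger and Maisonobe [GGM] did this for $\mathbb C^n$ stratified by the coordinate hyperplanes. Dupont [Du] promoted their equivalence to an equivalence of stacks. By gluing, she treated two families of spaces locally isomorphic to this model: generic line arrangements and smooth toric varieties. The toric relations were later corrected by Guminov [Gu]. Other descriptions include the inductive one of MacPherson and Vilonen [MV], and that of Kapranov and Schechtman [KaS] for real arrangements.

A second line of work glues on the conormal variety $\Lambda\subset T^*X$ instead of on $X$. Gelfand, MacPherson and Vilonen [GMV] described the data carried by $\Lambda$ in codimension at most one. Braden and Grinberg [BG] obtained in this way the quivers of rank stratifications. Braden [Br] obtained those of Grassmannians of types A and D, using that their conormal varieties have normal crossings in codimension two. For complex coefficients, Kashiwara and Vilonen [KV] proved that codimension three imposes no further condition; their theorem does not supply a quiver. Lőrincz and Walther [LW] computed, case by case, the quivers of equivariant $\mathcal D$-modules on irreducible spherical vector spaces.

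Our aim is to extend Dupont's equivalence of stacks to every Whitney stratification that satisfies the following condition:

**(NC)** *The conormal variety has normal crossings outside an analytic subset of codimension at least three.*

The closures of the strata may be singular. We assume no group action and no conical structure, and the coefficient field $k$ is arbitrary.

Section 1 fixes definitions. In Section 2 we define a stack $\mathfrak C_\Lambda$ of quiver representations. An object consists of a twisted local system on the smooth part of $\Lambda$ and a pair of maps wherever two branches meet in codimension one, subject to explicit relations. Morse groups define a functor $\mathsf M$ on the stack $\mathfrak P_X$ of perverse sheaves. In Section 3 we prove the main theorem.

**Theorem 0.1.** *For every Whitney stratified complex manifold $X$ satisfying (NC), and every field $k$, the functor $\mathsf M:\mathfrak P_X\to\mathfrak C_\Lambda$ is an equivalence of stacks.*

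The statement becomes false if normal crossings are required only outside codimension two (Remark 3.7).

In Section 4 we replace smooth toric varieties by smooth spherical varieties under any connected reductive group.

**Theorem 0.2.** *The orbit stratification of a smooth spherical variety satisfies (NC). Over any field, its perverse sheaves, equivariant or not, are the finite-dimensional representations of the doubled graph of Definition 4.3. This graph has one vertex for each orbit. Each vertex carries a module over the group algebra of a lattice, and the relations have the form*
$$t^{z}=-1,\qquad t^{\nu_D}=1,\qquad v_{\bar a}v_a=1-t^{\nu_a},\qquad v_av_{\bar a}=1-t^{\nu_a},\qquad v_{b'}v_a=v_{a'}v_b\ \text{ or }\ 0.$$

Several ingredients come from earlier work. The use of Picard–Lefschetz maps between Morse groups is from [GMV], and the reduction to normal crossings by Fourier transform is from [BG, Br]. The twist by a square root of the canonical bundle is Kashiwara's [Ka]. For nodal curves, a relation like (Q2) below appears in [BK]. Lemma 3.5 is a topological counterpart of the elimination of "valleys" in [Br]. We do not use [KV].

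## 1. Definitions and notation

### 1.1. Perverse sheaves and Morse groups

Let $X$ be a complex manifold of dimension $n$. Write $\pi:T^*X\to X$ for the projection and $\omega=\sum d\xi_i\wedge dx_i$. Local systems have finite rank, and $k_X[n]$ is perverse. The letter $\Lambda$ denotes a closed conic complex analytic Lagrangian subset of $T^*X$. The *conormal variety* of a complex analytic Whitney stratification is $\Lambda=\bigcup_O T^*_OX$. It contains the microsupport $SS(F)$ of every complex $F$ constructible along the strata.

Let $F$ be perverse with $SS(F)\subset\Lambda$. A point $x$ is *critical* for a holomorphic function $f$ if $df_x\in\Lambda$. The *Morse group* at an isolated critical point is
$$\Phi_f(F)=\big(R\Gamma_{\{\operatorname{Re}f\ge \operatorname{Re}f(x)\}}F\big)_x .$$
We use the following standard facts. For the first two see [GM] and [KS, §§2.7, 5.4, 7.5, 8.6, 10.3]; for the third see [Ma].

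**(M1)** The group $\Phi_f(F)$ is concentrated in degree $0$, hence exact in $F$. Suppose the graph of $df$ meets $\Lambda$ transversally at a smooth point. Then $\Phi_f(F)$ is locally constant in families of such functions, and it vanishes exactly when the corresponding component of $\Lambda$ is not in $SS(F)$.

**(M2)** Take a small ball $\mathbb B$ about $x$, and then a small disc $\Delta$ about $f(x)$. Over $\partial\mathbb B\cap f^{-1}(\bar\Delta)$, no nontrivial combination of $df$ and the conormal to $\partial\mathbb B$ lies in $\Lambda$. This persists under small perturbations of $f$ and $\Lambda$. We call $U=\mathbb B\cap f^{-1}(\Delta)$ a *Milnor set*, also after perturbing $f$. The complex $Rf_*(F|_U)$ is locally constant off the critical values, and its vanishing cycles are the sums of the Morse groups. The groups $H^\bullet_{\{\operatorname{Re}f\ge\gamma\}}(U,F)$ are locally constant in $(f,\gamma)$ as long as $\gamma$ is not the real part of a critical value.

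**(M3)** The cross product $\Phi_{f_1}(F_1)\otimes\Phi_{f_2}(F_2)\to\Phi_{f_1+f_2}(F_1\boxtimes F_2)$ is an isomorphism. It is induced by inclusions of supports, so it is compatible with the groups in (M2).

### 1.2. Normal crossings of the conormal variety

For $r\le\min(2,n)$ put
$$\Lambda^{(r)}=\{x_i\xi_i=0\ \ (i\le r),\quad \xi_i=0\ \ (i>r)\}\subset T^*\mathbb C^n .$$
This is a union of $2^r$ Lagrangian planes.

**Definition 1.1.** A point $p\in\Lambda$ is a *normal crossing point* if some germ of holomorphic symplectomorphism $(T^*X,p)\to(T^*\mathbb C^n,0)$ takes $\Lambda$ onto a union of planes of some $\Lambda^{(r)}$. Such a *chart* need not be homogeneous. The point is a *node* if there are exactly two branches and they meet in codimension one. It is a *corner* if there are three or four branches.

Condition (NC) says that all points outside a closed analytic subset of dimension at most $n-3$ are normal crossing points.

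**Examples.** The condition is local on $X$. It holds for a normal crossing divisor in any manifold. It holds for a finite union of lines through $0\in\mathbb C^n$, $n\ge3$, no three of them coplanar. By Proposition 4.1, it holds for the degeneracy loci of any map of vector bundles that is transverse to the rank stratification.

## 2. The stack of quiver representations

### 2.1. Definition of the stack $\mathfrak C_\Lambda$

On each smooth branch of $\Lambda$ let $\mathcal L=K_\Lambda\otimes\pi^*K_X$, where $K$ denotes the canonical bundle. Let $\mathcal L^\times$ be the complement of its zero section.

Let $p$ be a node. A *frame* at $p$ consists of:

- an ordering $(\Lambda_1,\Lambda_2)$ of the branches, whose intersection we call $Z$;
- a nonzero vector $\alpha\in T_p\Lambda_1/T_pZ$;
- an element $s\in\mathcal L^\times_p$ on the branch $\Lambda_1$.

Frames form a manifold $\mathcal F$. By means of tubular neighbourhoods, a local system on $\mathcal L^\times$ over the smooth locus of $\Lambda$ specializes to a local system on $\mathcal F$. We denote both by the same letter.

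Define $\theta:\mathcal F\to\mathcal F$ by reversing the ordering and sending $(\alpha,s)$ to the pair $(\beta,s')$ such that
$$\omega(\alpha,\beta)=1,\qquad s'(\beta\wedge\eta)=-s(\alpha\wedge\eta)\quad\text{for }\eta\in\det T_pZ. \tag{1}$$
Let $\nu$ be the loop that rotates $\alpha$ and $z$ the loop that rotates $s$. For real $a,b$, write $t^{a\nu+bz}$ for parallel transport along $(e^{2\pi i a\vartheta}\alpha,e^{2\pi i b\vartheta}s)$, $0\le\vartheta\le1$. From (1) we get $\theta(c\alpha,c's)=(c^{-1}\beta,c^2c's')$ and
$$\theta_*z=z,\qquad\theta_*\nu=2z-\nu,\qquad\theta^2(\alpha,s)=(-\alpha,-s). \tag{2}$$

In a chart at a corner, each plane has coordinates $(y_1,y_2,x_3,\dots,x_n)$, where $y_j$ is $x_j$ or $\xi_j$. These coordinates and a local trivialization of $\pi^*K_X$ trivialize $\mathcal L$. A local system near the corner then amounts to local systems on four tori with coordinates $(y_1,y_2,s)$. We put $0$ on a missing plane. Across $y_j=0$, the map $\theta$ becomes
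$$\theta_j:(y_j,s)\longmapsto(\pm y_j^{-1},\mp y_j^2s),$$
with upper signs when $y_j=\xi_j$. The maps $\theta_1$ and $\theta_2$ commute.

**Definition 2.1.** An object of $\mathfrak C_\Lambda(X)$ is a local system $M$ on $\mathcal L^\times$ over the smooth locus of $\Lambda$, together with a morphism $u:M\to\theta^*M$ on $\mathcal F$, such that:

- **(Q1)** the monodromy $t^z$ along the fibres of $\mathcal L^\times$ is $-1$;
- **(Q2)** $u\circ u=t^{(z-\nu)/2}(1-t^\nu)$;
- **(Q3)** at every corner, the maps $u_1,u_2$ covering $\theta_1,\theta_2$ commute.

Morphisms are morphisms of local systems that commute with $u$.

Condition (Q3) is independent of the chart. With four branches, each torus is the product of $\mathcal L_p^\times$ and two punctured normal lines. With three, it says that the composites from one end branch to the other vanish. The definition is local, so $\mathfrak C_\Lambda$ is a stack of abelian categories on $X$.

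**Remark 2.2.** Let $\Lambda'$ be a union of planes of $\Lambda^{(r)}$. Then $\mathfrak C_{\Lambda'}$ is the full substack of $\mathfrak C_{\Lambda^{(r)}}$ of objects that vanish on the other planes. Indeed, if $M$ vanishes on one branch of a node, (Q2) says that $t^\nu=1$ on the other, so that $M$ extends across the node. Local systems also extend across codimension two, and their morphisms extend across any nowhere dense analytic subset.

### 2.2. The functor $\mathsf M$

Let $F$ be perverse with $SS(F)\subset\Lambda$, and let $p$ be a smooth point or a node. A *test function* at $p$ is a holomorphic germ $f$ on $X\times\mathbb C^m$ with differential $(p,0)$, such that the graph of $df$ is transverse to each branch of $\Lambda\times\mathbb C^m$. Its Morse group is taken with coefficients in $F\boxtimes k[m]$.

On each branch, the differential of $df-(\xi,0)$ is an isomorphism
$$J_f:T_p\Lambda\oplus\mathbb C^m\longrightarrow T^*_{\pi(p)}X\oplus(\mathbb C^m)^* .$$
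Its determinant is an element $\operatorname{disc}f\in\mathcal L^\times_p$.

Recall that morphisms of local systems descend along a surjective submersion with connected fibres. Local systems themselves descend if the fibres are also simply connected.

**Proposition 2.3.** *The Morse groups of test functions $f$ at smooth points are the stalks at $\operatorname{disc}f$ of a local system $M$ satisfying (Q1).*

*Proof.* Fix $m\ge1$. By (M1) and linear interpolation, the Morse groups form a local system on the manifold of $2$-jets of test functions. The Lagrangian plane $T_p\Lambda\oplus\mathbb C^m$ is determined by its projection $W$ to the base and a quadratic form $q$ on $W$. Up to a constant, $\operatorname{disc}f$ is the determinant of $f''|_W-q$. So $\operatorname{disc}$ is a surjective submersion whose fibres are products of an affine space with $SL(W)/SO(W)$. These are connected and simply connected, and the local system descends.

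Adding $y^2/2$ in a new variable preserves the discriminant and, by (M3), the Morse group. This identifies the local systems for different $m$. Finally, rotating $c$ in $cy^2$ acts by $-1$. ∎

Now let $p$ be a node with ordered branches, let $f$ be a test function at $p$, and consider a perturbation $f_\zeta=f+\zeta g$. The graph of $df_\zeta$ meets the two branches at points $p_1(\zeta),p_2(\zeta)$, with critical values $c_1(\zeta),c_2(\zeta)$. Write $w_j=p_j'(0)=(e_j,f''e_j+dg)$.

The Liouville form vanishes on $\Lambda$, so $c_j'(\zeta)$ is the value of $g$ at the $j$-th critical point. Hence $c_j''(0)=dg(e_j)$ and
$$c_1(\zeta)-c_2(\zeta)=\tfrac12\,\omega(w_1,-w_2)\,\zeta^2+O(\zeta^3).$$
We call $f_\zeta$ a *test family* if $\omega(w_1,-w_2)=1$. Its *frame* is $(w_1,\operatorname{disc}_1f)$. Since $J_f(w_1)=J_f(w_2)=-dg$, the image of this frame under $\theta$ is $(-w_2,\operatorname{disc}_2f)$.

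Let $E$ be the Morse group of $f$. When $\operatorname{Re}c_1\ne\operatorname{Re}c_2$, (M2) gives an exact sequence
$$0\to\Phi^+(\zeta)\to E\to\Phi^-(\zeta)\to0. \tag{3}$$
Here $\Phi^+(\zeta)$ is the Morse group of $f_\zeta$ at the critical point whose value has the larger real part, and $\Phi^-(\zeta)$ is the other one. Let $\iota_j$ and $q_j$ be the two maps of (3) for $\zeta=i^j\epsilon$, with $\epsilon>0$ small. Then $q_2\iota_0$ maps the stalk of $M$ at the frame to the stalk at its image under $\theta$.

**Proposition 2.4.** *The maps $q_2\iota_0$ depend only on the frame. They define a morphism $u:M\to\theta^*M$ satisfying (Q2).*

*Proof.* By (M2) these maps are locally constant in the test family. By (M3) they are unchanged on adding $y^2/2$. So it suffices to show that, for $m\ge3$, the map from jets of test families to frames is a surjective submersion with connected fibres.

A frame prescribes both discriminants of $f$, by (1). Given such an $f$, the admissible covectors $dg$ form a nonempty affine space. It remains to study the Hessians $f''$.

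The tangent planes of the two branches lie in a pencil of Lagrangian planes. Their sum projects onto a subspace $W$, and their intersection onto a hyperplane $\ker l\subset W$. One member of the pencil projects onto $\ker l$. The others correspond to quadratic forms $q+cl^2$ on $W$, and we choose $q$ to belong to one of the branches. Put $h=f''|_W-q$. The two discriminants are independent linear combinations of
$$\det h\qquad\text{and}\qquad\det(h|_{\ker l})=\det h\cdot h^{-1}(l,l).$$
Prescribing them amounts to prescribing $\det h\ne0$ and $h^{-1}(l,l)$. This pair of functions is submersive and takes every value. Since $\dim W\ge3$, Witt's theorem shows that each fibre is one orbit of the stabilizer of $l$ in $SL(W)$, a connected group. Thus $u$ is well defined.

For (Q2), let $R=t^{\nu/4}$ be transport along a quarter turn of $\zeta$. We claim that $q_{j\pm1}\iota_j=R^{\pm1}$. A class in the image of $\iota_j$ is supported over the horizontal ray running to the right from its critical value. As $\zeta$ turns, this ray continues to miss the other critical value until after the two real parts have exchanged their order. At that moment the quotient map of (3) is defined, and it returns the transported class. This proves the claim.

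It follows that $E=\operatorname{im}\iota_2\oplus\operatorname{im}\iota_1$. Write $\iota_0=\iota_2A+\iota_1A'$. Applying $q_1$, $q_2$ and $q_3$ gives
$$A=R^2,\qquad q_2\iota_0=RA',\qquad R^{-1}=RA+q_3\iota_1A'.$$
The family $f+\zeta\, ig$ is a test family for the opposite ordering, so $q_3\iota_1$ is also a value of $u$. Hence $uR^{-1}u=R^{-1}-R^3$. By (2), $uR^{-1}=t^{\nu/4-z/2}u$, and (Q2) follows. ∎

We put $\mathsf MF=(M,u)$. This functor is exact and commutes with restriction to open sets. Condition (Q3) is proved in the next section.

## 3. Category and stack of perverse sheaves

### 3.1. The equivalence of Galligo, Granger and Maisonobe

Let $A_1$ be the algebra of diagrams $\Psi\rightleftarrows\Phi$, with arrows $\mathrm{can}$ and $\mathrm{var}$, in which $1-\mathrm{var}\,\mathrm{can}$ and $1-\mathrm{can}\,\mathrm{var}$ are inverted. By [GGM], perverse sheaves on $\mathbb C^r$ with the coordinate stratification are the finite-dimensional $A_1^{\otimes r}$-modules, and external products correspond to tensor products. For arbitrary $k$, see [Ly] and [Gu, §2]. We need only $r\le2$.

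**Proposition 3.1.** *Let $\Lambda$ be a union of planes of $\Lambda^{(r)}$. Then $\mathsf M$ is an equivalence from the stack of perverse sheaves with microsupport in $\Lambda$ to $\mathfrak C_\Lambda$.*

*Proof.* By Remark 2.2 and (M1) we may take $\Lambda=\Lambda^{(r)}$. It suffices to compare stalks. The last $n-r$ variables affect neither side. By conicity, we are reduced to global sections with $n=r$. The case $r=0$ is clear.

Let $r=1$. The frames form two tori, exchanged by $\theta$. Use one of the two maps $\theta$ to identify them, and compose the opposite arrow with $t^{(\nu-z)/2}$. By (2), (Q1) and (Q2), both composites of the arrows become $1-t^\nu$. So $\mathfrak C_\Lambda(\mathbb C)$ is the category of finite-dimensional $A_1$-modules.

Now use the test family $x^2/2+\zeta x$, for which $E=H^0_{\mathbb R}(\mathbb C,F)$. The map $q_2\iota_0$ is the restriction $H^0_{\mathbb R_{\ge0}}\to H^0_{\mathbb R}\to H^0_{\mathbb R_{>0}}$. The map $q_3\iota_1$ is the coboundary
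$$H^{-1}(\{\operatorname{Im}x<0\},F)\to H^0_{\mathbb R}\to H^0_{\{\operatorname{Im}x\ge0\}}.$$
Up to sign and parallel transport, these are $\mathrm{var}$ and $\mathrm{can}$. So $\mathsf M$ is an equivalence.

Let $r=2$. By (Q3), the objects of $\mathfrak C_\Lambda(\mathbb C^2)$ are the finite-dimensional $A_1^{\otimes2}$-modules. Discriminants are multiplicative, so (M3) gives a natural isomorphism $\mathsf M(F_1\boxtimes F_2)\simeq\mathsf MF_1\otimes\mathsf MF_2$. This object satisfies (Q3). Every finite-dimensional $A_1^{\otimes2}$-module is a module over $A_1/I\otimes A_1/I$ for some ideal $I$ of finite codimension, and has a free presentation over that algebra. By exactness, (Q3) holds for all $F$, and $\mathsf M$ is the tensor square of the equivalence for $r=1$. ∎

### 3.2. Microlocalization along a stratum

Let $\Lambda$ be the conormal variety of a Whitney stratification. Working locally, assume that $X=S\times\mathbb B$, where $S$ is a ball, $\mathbb B$ is a ball about $0$ in $V=\mathbb C^d$, and $O=S\times0$ is a stratum. Put $Y=T_O^*X=S\times V^*$. Identify $T^*(S\times V)$ with $T^*Y$ by the symplectic map
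$$(x',x;\xi',\xi)\longmapsto(x',\xi;\xi',-x),$$
and trivialize $K_X$ and $K_Y$ by constant volume forms.

For $\tau>0$, let $F_\tau$ be the pullback of $F$ under $(x',x)\mapsto(x',\tau x)$. Its microsupport lies in
$$\Lambda_\tau=\{(x',x;\xi',\xi):(x',\tau x;\tau\xi',\xi)\in\Lambda\},$$
which is the dilate of $\Lambda$ by $\tau^{-1}$ in the fibres of $T^*Y$. The limit $\Lambda_0$ is the normal cone of $\Lambda$ along $Y$. It is Lagrangian and conic for both cotangent structures, so $\langle x,\xi\rangle=0$ on it.

Let $F_0$ be the specialization of $F$ along $O$, that is, the nearby cycles of $(F_\tau)$. Let $\mu F=\mu_OF[d]$ be its shifted Fourier–Sato transform. Both are perverse, with microsupport in $\Lambda_0$ [KS, 6.4.1, 10.3.19].

Let $Y^\circ\subset Y$ be an open set of normal crossing points of $\Lambda$. At a point of $Y^\circ$, choose a chart $\chi$ taking the branch $Y$ to the zero section. Its conjugates $\chi_\tau=\tau^{-1}\chi\tau$ by fibre dilations are symplectic, and they take $\Lambda_\tau$ to a fixed union of planes. They extend holomorphically to $\tau=0$, where $\chi_0$ is the cotangent lift of $\chi|_Y$. This has two consequences.

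First, Proposition 3.1 applies to $\Lambda_0$ locally over $Y^\circ$.

Second, $(\Lambda_\tau,\omega)_{0\le\tau\le1}$ is a locally trivial family near $Y^\circ$. Transport a pair $(M,u)$ from $\tau=1$ to $\tau=0$, and extend it by conicity. This gives a pair $\operatorname{sp}(M,u)$ on $\Lambda_0\cap T^*Y^\circ$. The functor $\operatorname{sp}$ is exact, and it preserves and reflects (Q3) at corners in $Y^\circ$.

**Proposition 3.2.** *There is a natural isomorphism $\operatorname{sp}(\mathsf MF)\simeq\mathsf M(\mu F|_{Y^\circ})$. In particular, $\mathsf MF$ satisfies (Q3).*

*Proof. Specialization.* A test function $f$ for $F_\tau$ corresponds to the test function $\tau f(x',x/\tau)$ for $F$, auxiliary variables being left unchanged. Discriminants and frames correspond up to positive real factors. So $\mathsf MF_\tau$ is the transport of $\mathsf MF$.

Take a test function or test family for $\Lambda_0\subset T^*(S\times V)$, at a point of $T^*Y^\circ$. Using $\chi_\tau$, extend it analytically to one for $\Lambda_\tau$. Its Morse groups and the sequences (3) are computed from open sets $U'$ which are Milnor sets or their intersections with regular sublevel sets. The boundaries of these sets are non-characteristic for $\Lambda_0$. They remain so for $\Lambda_\tau$ with $\tau$ small, and under small enlargements of $U'$.

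By the non-characteristic deformation lemma [KS, 2.7.2], $R\Gamma(U',F_\tau)$ is unchanged by these enlargements. The definition of nearby cycles therefore gives
$$R\Gamma(U',F_0)\simeq R\Gamma(\overline{U'},F_0)\simeq R\Gamma(U',F_\tau)\qquad(0<\tau\ll1).$$
These isomorphisms come from restriction maps, so they are compatible with (3) and with families. Thus $\operatorname{sp}(\mathsf MF)\simeq\mathsf MF_0$ on $\Lambda_0\cap T^*Y^\circ$.

*Fourier transform.* Write $y$ for the coordinate on $V^*$. Let $g$ be a test function for $\Lambda_0\subset T^*Y$. Then $g+\langle x,y\rangle$ is a test function at the same point for $\Lambda_0\subset T^*(S\times V)$, with $y$ among the auxiliary variables. Indeed, one of its critical equations is $y=\xi$, and eliminating $y$ leaves the critical equations of $g$. The discriminants agree up to a constant sign, which we absorb in the volume form of $Y$. The critical values agree because $\langle x,\xi\rangle=0$ on $\Lambda_0$. Test families correspond likewise, with the same frames.

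Put $b=\operatorname{Re}\langle x,y\rangle$, and let $\rho$ be the projection that forgets $x$. We omit pullbacks and shifts, so that $\mu F=R\rho_*R\Gamma_{\{b\ge0\}}F_0$. For $h=\operatorname{Re}g-\gamma$, the inclusion $\{h\ge0,\ b\ge0\}\subset\{h+b\ge0\}$ gives a morphism
$$R\Gamma_{\{h\ge0\}}\mu F\longrightarrow R\rho_*R\Gamma_{\{h+b\ge0\}}F_0 . \tag{4}$$
It is defined at all levels $\gamma$ and in families. Restricting it to Milnor sets gives morphisms of Morse groups and of the sequences (3), hence a morphism $\mathsf M(\mu F)\to\mathsf MF_0$. We must show that it is bijective on Morse groups.

First, (4) is an isomorphism. The difference of the two supports is the disjoint union of
$$\{h<0,\ b\ge-h\}\subset\{h<0,\ b>0\}\quad\text{and}\quad\{h>0,\ -h\le b<0\}\subset\{h>0,\ b<0\}.$$
Each is closed in the indicated open cone, and its complement meets every ray of that cone in a nonempty interval. The conic complex $F_0$ has no cohomology with such supports [KS, 3.7.3].

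Next let $y_0$ be the critical point of $g$. Take $\gamma=\operatorname{Re}g(y_0)$ and put $x_0=-\partial_yg(y_0)$. Compactify $V$ radially to a closed ball $\bar V$, and let $\bar F_0$ be the direct image of $F_0$. The function $H=(h+b)/\sqrt{1+|x|^2}$ extends to the compactification. By proper base change, the stalk at $y_0$ of the target of (4) is the cohomology of $R\Gamma_{\{H\ge0\}}\bar F_0$ on $\bar V\times\{y_0\}$.

On this fibre, the $y$-derivative of $H$ is $(x-x_0)/\sqrt{1+|x|^2}$, which vanishes only at $x_0$. Moreover $\bar F_0$ is constant in $y$. Hence, on this fibre, the cone of
$$(\bar F_0)_{\{H>0\}}\to R\Gamma_{\{H\ge0\}}\bar F_0$$
is supported at $x_0$, where its stalk is the Morse group of $g+\langle x,y\rangle$. The first complex is constant along the rays of the fibre and vanishes at $0$, so it has no cohomology. This proves bijectivity.

Every corner lies in some $T_O^*X$, so (Q3) follows from Proposition 3.1. ∎

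### 3.3. Gluing

**Theorem 3.3.** *Under (NC), $\mathsf M:\mathfrak P_X\to\mathfrak C_\Lambda$ is an equivalence of stacks.*

We use descending induction on the dimension of the strata. An equivalence of stacks can be checked on a basis of neighbourhoods of each point. So we may take $X=S\times\mathbb B$ as in §3.2, as small as we wish, and assume the theorem on $X\setminus O$.

Put $\mathcal A=\mathfrak P_X(X)$, $\mathcal B=\mathfrak C_\Lambda(X)$ and $\delta=k_O[\dim O]$. Both categories have finite length. Call an object *negligible* if it vanishes over $X\setminus O$. The negligible objects of $\mathcal A$ are the sums of copies of $\delta$. By (Q2), a negligible object of $\mathcal B$ extends to a local system on $\mathcal L^\times|_Y$. Since $Y$ is contractible, it is a sum of copies of $\mathsf M\delta$.

**Lemma 3.4.** *For $F\in\mathcal A$ and $j=0,1$, the functor $\mathsf M$ is bijective on $\operatorname{Ext}^j(\delta,F)$ and on $\operatorname{Ext}^j(F,\delta)$.*

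*Proof.* By (NC), we can take $Y^\circ$ to be the complement of an analytic set $Y'$ of dimension at most $n-3$. We have $\mu\delta=k_Y[n]$. Up to shift, the two direct images of $\mu F$ under $Y\to O$ are the two restrictions of $F$ to $O$ [KS, 4.3.2]. Therefore $\mu$ induces isomorphisms
$$\operatorname{Ext}^j(\delta,F)\simeq H^{j-n}(Y,\mu F),\qquad\operatorname{Ext}^j(F,\delta)\simeq H^{j-n}(Y,\mathbb D\mu F).$$
A perverse sheaf has no cohomology with support in $Y'$ in degrees below $-\dim Y'$, and $-\dim Y'\ge3-n$. So for $j\le1$ we may replace $Y$ by $Y^\circ$. By Propositions 3.1 and 3.2, the composite
$$\operatorname{Ext}^j(\delta,F)\to\operatorname{Ext}^j(\mathsf M\delta,\mathsf MF)\to\operatorname{Ext}^j(\operatorname{sp}\mathsf M\delta,\operatorname{sp}\mathsf MF)$$
is then bijective. It remains to see that the second map is injective.

For any $M\in\mathcal B$, a morphism $\mathsf M\delta\to M$ is a morphism of local systems on the branch $Y$ whose image is killed by $u$ at the nodes. So $\operatorname{sp}$ is bijective on $\operatorname{Hom}(\mathsf M\delta,M)$. In particular splittings of extensions lift, and $\operatorname{sp}$ is injective on $\operatorname{Ext}^1(\mathsf M\delta,M)$. The argument in the other variable is dual. ∎

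**Lemma 3.5.** *Let $M,M'\in\mathcal B$, and let $\varphi:M\to M'$ be a morphism over $X\setminus O$. Its graph extends to a subobject of $M\oplus M'$.*

*Proof.* Let $D\subset Y$ be the union of the hypersurfaces along which $Y$ meets the other components of $\Lambda$. It is conic, and it has normal crossings outside codimension three in $Y$. By the theorem of Lê and Saito [LS], the local fundamental group of the complement of such a hypersurface is abelian.

By conicity, for $S$ small this group is $\pi_1(Y\setminus D)$, and all components $D_i$ of $D$ pass through the centre of $S$. So $\pi_1(Y\setminus D)$ is generated by one meridian for each $D_i$. For $i\ne j$, the intersection $D_i\cap D_j$ is nonempty of codimension two, and hence contains a corner.

The frames over $D_i$ with first branch $Y$ form a connected manifold. Its loops include $z$ and the meridian of $D_i$. Because of the corners, they also include a meridian of each other $D_j$. Thus every local subsystem of $M\oplus M'$ on these frames comes from a unique local subsystem on the branch $Y$.

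Let $\Gamma$ be the graph of $\varphi$. It is defined on $\Lambda\setminus Y$ and is stable under $u$ there. Along $D_i$ consider $I_i=u(\Gamma)$ and $K_i=u^{-1}(\Gamma)$, regarded as local subsystems on $Y$. Relation (Q2) gives $I_i\subset K_i$.

At a corner of $D_i\cap D_j$, relation (Q3) says that the composite through $Y$ is either zero or equal to the composite through the fourth branch. The latter uses only nodes outside $Y$, so it preserves $\Gamma$. Hence $I_i\subset K_j$. Therefore $\Gamma$, completed by $\sum_iI_i$ on $Y$, is a subobject. ∎

*End of the proof of Theorem 3.3.* Call an object *minimal* if it has no nonzero negligible subobject or quotient. Every object has a three-step filtration with negligible ends and minimal middle.

Restriction is an equivalence from the minimal objects of $\mathcal A$ to $\mathfrak P_X(X\setminus O)$ [BBD]. On the minimal objects of $\mathcal B$ it is clearly faithful. It is also full. Indeed, the projection to $M$ of the subobject in Lemma 3.5 has negligible cokernel, and its kernel is a negligible subobject of $M'$, so this projection is an isomorphism.

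By Lemma 3.4, $\mathsf M$ preserves minimal objects. The induction hypothesis now shows that it is an equivalence on them. Two applications of Lemma 3.4 with $j=1$ show that $\mathsf M$ is essentially surjective.

Finally let $F,G\in\mathcal A$. Let $F'\subset F$ be the smallest subobject with negligible quotient, and $G'\subset G$ the largest negligible subobject. Morphisms $F'\to G/G'$ are the same as morphisms between the minimal middle terms of $F$ and $G$. By Lemma 3.4 the same holds after applying $\mathsf M$. So $\mathsf M$ is bijective on $\operatorname{Hom}(F',G/G')$. Apply Lemma 3.4 and the five lemma, in turn, to
$$0\to\operatorname{Hom}(F',G')\to\operatorname{Hom}(F',G)\to\operatorname{Hom}(F',G/G')\to\operatorname{Ext}^1(F',G'),$$
$$0\to\operatorname{Hom}(F/F',G)\to\operatorname{Hom}(F,G)\to\operatorname{Hom}(F',G)\to\operatorname{Ext}^1(F/F',G).$$
It follows that $\mathsf M$ is fully faithful. ∎

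**Corollary 3.6.** *Assume (NC) and $\operatorname{char}k=2$. For every connected stratum $O$, the characteristic cycle of $IC(O,k)$ is $[\overline{T_O^*X}]$.*

*Proof.* Take $M$ constant of rank one on this component, zero elsewhere, and $u=0$. Since $-1=1$, this is a simple object of $\mathfrak C_\Lambda(X)$. Over the open set where $O$ is closed, it equals $\mathsf M(k_O[\dim O])$. So it is $\mathsf M(IC(O,k))$. ∎

**Remark 3.7.** The codimension in (NC) cannot be lowered. Stratify $\mathbb C^2$ by the three lines $xy(x-y)=0$. Apart from its origin, $\Lambda$ has only smooth points and nodes. Assume $\operatorname{char}k\ne2$, and let $F$ be the perverse sheaf on $\mathbb C^2\setminus0$ obtained by extending the local system of $\sqrt{xy(x-y)}$ by zero.

Along each line, at a constant conormal covector, the Morse group of $F$ has trivial monodromy. So $\mathsf MF$ extends to an object of $\mathfrak C_\Lambda(\mathbb C^2)$ that vanishes on $T_0^*\mathbb C^2$. However, $F$ has monodromy $-1$ along the scalar circle, so its perverse extensions are the sheaves $j_!F\oplus k_{\{0\}}^m$. The complex link minus the lines is a thrice punctured disc, so their Morse groups at $0$ have dimension $2+m$. Thus $\mathsf M$ is not essentially surjective.

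## 4. Application to smooth spherical varieties

### 4.1. Review of spherical varieties

Let $G$ be a connected complex reductive group and $B$ a Borel subgroup. A normal $G$-variety $Y$ is *spherical* if it has a dense $B$-orbit, which we denote by $\mathring Y$. We use the following facts; see [BLV], [Lu] and [Ti].

**(S1)** A spherical variety has finitely many $G$-orbits, and each is spherical. The dual of a spherical module is spherical.

**(S2)** Let $Z$ be an orbit in a smooth spherical variety. Then $\mathring Z$ has an open neighbourhood $P$-isomorphic to $P\times^{L_Z}W$, with zero section $\mathring Z=P/L_Z$. Here $P\supset B$ is parabolic with a Levi decomposition $P=P_uL$, we have $[L,L]\subset L_Z\subset L$, and $W$ is a spherical $L_Z^\circ$-module.

**(S3)** A $B$-semi-invariant rational function on an irreducible $G$-stable subvariety of a normal $G$-variety is the restriction of a $B$-semi-invariant rational function on the ambient variety.

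Whenever $\mathring Z=P/L_Z$ with $[L,L]\subset L_Z\subset L$, the group $P$ is the stabilizer of $\mathring Z$. Indeed, the stabilizer contains $P$ and also gives such a presentation [BLV], so both unipotent radicals have the dimension of a $B_u$-orbit in $\mathring Z$.

From now on $X$ is a smooth spherical variety with its orbit stratification, which is Whitney. Put $Y_O=T_O^*X$. The first assertion below is due to Panyushev [Pa].

**Proposition 4.1.** *Each $Y_O$ is spherical, and $X$ satisfies (NC).*

*Proof.* Apply (S2) to $O$. Over $\mathring O$ we have $Y_O=P\times^{L_O}W^*$, which has a dense $B$-orbit by (S1).

Locally $X=S\times W$, and $\Lambda$ is a union of components of $S\times\Lambda_W$, where
$$\Lambda_W=\{(x,\xi)\in W\times W^*:\langle\mathfrak l_Ox,\xi\rangle=0\}.$$
This is also the conormal variety of the orbits in $W^*$. A point of $Y_O$ corresponds to a point $\xi$ of the zero section of $T^*W^*$.

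Suppose the orbit of $\xi$ has codimension at most two. Then (S2), applied to $W^*$, gives a slice which is a spherical module of dimension at most two. A connected reductive subgroup of $GL_2$ with a dense Borel orbit is a maximal torus or contains $SL_2$. So the orbits in the slice are unions of coordinate strata, and our point is a normal crossing point. The remaining points lie in finitely many $G$-orbits of codimension at least three in $\Lambda$. ∎

### 4.2. Description of the category of perverse sheaves

On $Y_O$, the bundle $\mathcal L$ is the pullback of $K_O^{\otimes2}$. The variety $\mathcal L^\times|_{Y_O}$ is spherical for $G\times\mathbb C^*$. Let $\mathcal X_O\subset X^*(B)\times\mathbb Z$ be the lattice of weights of its semi-invariant rational functions, and put
$$N_O=\operatorname{Hom}(\mathcal X_O,\mathbb Z).$$
The arguments of the semi-invariants give a homotopy equivalence from the open orbit $\mathcal L^\times|_{\mathring Y_O}$ to $(N_O\otimes\mathbb R)/N_O$. So $N_O$ is the fundamental group of this orbit. It contains the fibre class $z$. For each $B$-stable prime divisor $D\subset Y_O$, it contains the valuation $\nu_D$ along the preimage of $D$, which is the class of a meridian.

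Consider the graph whose vertices are the orbits and whose edges are the connected components of the manifold of nodes. An edge is a dense open subset of a $G$-stable divisor in some $Y_O$. It lies in the closure of exactly one other $Y_{O'}$, and it joins $O$ to $O'$. An *arrow* $a$ is an oriented edge, and $\bar a$ is its opposite.

**Lemma 4.2.** *Let $a:O\to O'$ be an arrow, and $Z$ the dense orbit of its edge. The frames over $\mathring Z$ with first branch in $\overline{Y_O}$ are $B\times\mathbb C^*$-isomorphic to $\mathcal L^\times|_{\mathring Y_O}$. Under this isomorphism, semi-invariants correspond to their leading terms, and local systems to their specializations. Moreover $N_O=N_{O'}$.*

*Proof.* The union of $Z$ and the dense $G$-orbit of $Y_O$ is a smooth spherical variety. By (S2), $\mathring Y_O\cup\mathring Z=P\times^{L_Z}\mathbb C$. This identifies it with the normal bundle of $\mathring Z$. The equivariant line bundle $\mathcal L$ is the pullback of its restriction to the zero section, and the first two assertions follow. The last holds because $\theta$ is $G\times\mathbb C^*$-equivariant. ∎

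Each connected component of the graph therefore has a single lattice $N$. For an arrow $a$, let $\nu_a\in N$ be the class of the loop $\nu$ on its frames, that is, the valuation along the edge. It is nonzero modulo $z$, and $\nu_{\bar a}=2z-\nu_a$ by (2).

On each component, choose a linear form $\lambda:N\to\mathbb R$ with $\lambda(z)=0$ and all $\lambda(\nu_a)\ne0$. Call $a$ *positive* if $\lambda(\nu_a)>0$. We write $t^\nu\in k[N]$ for the element given by $\nu\in N$.

**Definition 4.3.** An object of $\mathcal C_X$ consists of a finite-dimensional $k[N_O]$-module $M_O$ for each orbit, and a $k[N]$-linear map $v_a:M_O\to M_{O'}$ for each arrow $a:O\to O'$, such that:

1. $t^z=-1$ on each $M_O$, and $t^{\nu_D}=1$ on $M_O$ for each $B$-stable prime divisor $D\subset Y_O$ that is not the closure of an edge;
2. $v_{\bar a}v_a=1-t^{\nu_a}$ and $v_av_{\bar a}=1-t^{\nu_a}$ for each positive arrow $a$;
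3. at a corner with four branches, the two paths of length two from any branch to the opposite one agree; at a corner with three branches, the paths of length two from one end branch to the other vanish.

Morphisms are families of module maps that commute with the $v_a$.

**Examples.**

- If $G$ is a torus, the vertices are the cones of the fan and $N=X_*(G)\oplus\mathbb Zz$. An edge adds one ray to a cone, and $\nu_a$ is, up to sign and modulo $2z$, the generator of that ray. There are no relations $t^{\nu_D}=1$, and all corners have four branches. After rescaling arrows by units, this is the description of [Du] as corrected in [Gu].
- Let $SO_n\times\mathbb C^*$ act on $\mathbb C^n$, $n\ge5$. The graph is the chain formed by the origin, the punctured quadric cone and the open orbit. There are no corners. Relation 1 reduces $k[N]$ to $k[t^{\pm1}]$, where $t$ is the monodromy around the cone. Up to units, the composites along the two edges are $1-(-1)^nt$ and $1-t$.

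**Theorem 4.4.** *For every smooth spherical variety $X$ and every field $k$, the category of perverse sheaves constructible along the orbits is equivalent to $\mathcal C_X$.*

To deduce this from Theorem 3.3, we must choose base points on the branches compatibly with $\theta$. Arbitrary choices would introduce monomial factors into relation 3. We obtain compatible ones by smoothing an open part of $\Lambda$ with the moment map.

**Lemma 4.5.** *One can choose semi-invariants $\varphi_{O,\chi}$ on $\mathcal L^\times|_{\mathring Y_O}$, multiplicative in their weight $\chi\in\mathcal X_O$, such that $\varphi_{O',\chi}\circ\theta$ is a positive real multiple of $\varphi_{O,\chi}$ for every positive arrow $O\to O'$.*

*Proof.* Fix a component of the graph having at least one edge. Let $\Theta$ be the union of the $\mathring Y_O$ and $\mathring Z$ over its vertices and edges. It is connected.

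By the proof of Lemma 4.2, $\mathring Y_O=P/L_0$, where $L_0$ is the kernel of the action of $L_Z$ on the normal line. The group $P$ is the same throughout $\Theta$, being the stabilizer of each of these orbits. So is $P_0=P_uL_0$, the intersection of the kernels of the weights of $\mathring Y_O$. The torus $A=P/P_0$ has cocharacter lattice $N/\mathbb Zz$, so $\lambda\in\mathfrak a^*$.

At the base point of $\mathring Z$, lift $\nu_a$ to an element $\kappa$ of the centre of $\mathfrak l_Z$. Then $\kappa\in\mathfrak b$. It acts on the normal lines of $Z$ in the source and target branches with weights $1$ and $-1$.

*Step 1: reduction to $K_X$.* Take a basis of $\mathfrak p_u$ and lifts of a basis of $\mathfrak a$. The wedge $\eta$ of the corresponding vector fields trivializes the canonical bundle of each $\mathring Y_O$. It is independent of the lifts, and it is semi-invariant with a weight independent of $O$.

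Since $\kappa$ has opposite weights on the two normal lines, the leading terms of $\eta$ at a node are $\alpha\wedge\eta_Z$ and $-\beta\wedge\eta_Z$, with the same $\eta_Z$. By (1), contraction with $\eta$ identifies $\mathcal L$ with $\pi^*K_X$ in such a way that $\theta$ is the identity on $\pi^*K_X$. It therefore suffices to prove the lemma for $\pi^*K_X^\times$, which is defined over all of $T^*X$.

*Step 2: smoothing $\Theta$.* Let $\mathbf m:T^*X\to\mathfrak p^*$ be the moment map. It vanishes on $\Lambda$. Since $P_u$ acts freely on $\Theta$, the variety $\{\mathbf m|_{\mathfrak p_u}=0\}$ is smooth along $\Theta$, of dimension $n+\dim A$. Let $\mathcal Z$ be its irreducible component containing $\Theta$.

Let $p\in\mathring Y_O$ have stabilizer $L_0$. The symplectic space $T_p\mathcal Z/\mathfrak p_up$ contains $\mathfrak a$ as a Lagrangian subspace on which $L_0$ acts trivially. Since $L_0$ is reductive, it acts trivially on the whole space. So $P_u\cdot\mathcal Z^{L_0}$ is dense in $\mathcal Z$. At an $L_0$-fixed covector, $\mathbf m$ vanishes on $\mathfrak l_0$. Hence $\mathbf m$ maps $\mathcal Z$ into $(\mathfrak p/\mathfrak p_0)^*=\mathfrak a^*$.

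The image of the differential of a moment map is the annihilator of the stabilizer. For $\mathbf m|_{\mathcal Z}$ this image is $\mathfrak a^*$ on $\mathring Y_O$, and $\nu_a^\perp$ on $\mathring Z$. Since $\lambda(\nu_a)\ne0$, the map is transverse to the line $\mathbb C\lambda$ along $\Theta$. Let $\mathcal Y$ be the irreducible component of the preimage of this line that contains $\Theta$. It is $P$-stable, and smooth of dimension $n+1$ along $\Theta$.

Define an invariant function $\epsilon$ on $\mathcal Y$ by $\mathbf m=-\epsilon\lambda$. It vanishes to first order along each $\mathring Y_O$. At the base point $p\in\mathring Z$ of an arrow $a$, let $y'$ and $y$ be local equations in $\mathcal Y$ of the source and target branches. Normalize them so that $\omega(\partial_y,\partial_{y'})=1$ at $p$. The Hamiltonian of $\kappa$ vanishes on both branches and has quadratic part $-yy'$. Therefore
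$$\lambda(\nu_a)\,\epsilon=yy'\cdot(\text{a unit equal to }1\text{ at }p). \tag{5}$$

The vector fields of $\mathfrak b$ span $T_pZ$, and that of $\kappa$ has a nondegenerate normal derivative. So the $B$-orbits near $p$ outside $Z$ have dimension $n$, and are open in the fibres of $\epsilon$. It follows that the two branches are the only $B$-stable prime divisors of $\mathcal Y$ through $p$.

*Step 3: leading coefficients.* At one vertex, choose semi-invariants whose weights form a basis of the lattice. Extend them to $\pi^*K_X^\times$ by (S3), restrict them over $\mathcal Y$, and take monomials. This gives semi-invariants $\varphi_\chi$ over $\mathcal Y$. Let $\varphi_{O,\chi}$ be the leading coefficient of $\varphi_\chi$ in $\epsilon$ along $\mathring Y_O$. It is semi-invariant and multiplicative in $\chi$.

Near the node $p$, Step 2 shows that $\varphi_\chi=y^i(y')^j\psi$ with $\psi$ a unit. By (5), the leading terms of $\varphi_{O,\chi}$ and $\varphi_{O',\chi}$ at $p$ are
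$$\lambda(\nu_a)^j\,y^{i-j}\psi\qquad\text{and}\qquad\lambda(\nu_a)^i\,(y')^{j-i}\psi .$$
The map $\theta$ is given by $y'=1/y$. So their ratio is a power of $\lambda(\nu_a)$, which is positive when $a$ is positive. ∎

*Proof of Theorem 4.4.* By Theorem 3.3 and Proposition 4.1, it suffices to identify $\mathfrak C_\Lambda(X)$ with $\mathcal C_X$.

The arguments of the $\varphi_{O,\chi}$ identify local systems on $\mathcal L^\times|_{\mathring Y_O}$ with local systems on $N_{\mathbb R}/N$, that is, with $k[N]$-modules $M_O$. A $B$-stable prime divisor of $Y_O$ meets the smooth locus of $\Lambda$ exactly when it is not the closure of an edge. So relation 1 says that the local system extends over the smooth locus and satisfies (Q1).

A morphism $u$ along an edge is determined by its restriction over $\mathring Z$, and every morphism over $\mathring Z$ extends. Let $a$ be positive. By Lemmas 4.2 and 4.5, $\theta$ induces the identity of $N_{\mathbb R}/N$ for $a$. By (2), for $\bar a$ it induces translation by $(z-\nu_a)/2$. Thus $u$ amounts to $k[N]$-linear maps
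$$v_a=u_a,\qquad v_{\bar a}=t^{(\nu_a-z)/2}u_{\bar a}.$$
Using $\nu_{\bar a}=2z-\nu_a$ and $t^z=-1$, relation (Q2) becomes
$$v_{\bar a}v_a=1-t^{\nu_a},\qquad v_av_{\bar a}=t^{\nu_a-z}(1-t^{-\nu_a})=1-t^{\nu_a}.$$

It suffices to check (Q3) at a general point of each component of the manifold of corners. With three branches, it says that an image is contained in a kernel on the middle branch, which is relation 3.

With four branches, apply (S2) to the smooth locus of the normalization of each component. The slice has dimension two, so the two edges are the only $B$-stable divisors of a branch through our point. In a chart, the $\varphi_{O,\chi}$ are therefore monomials in $(y_1,y_2,s)$ times units. Hence (Q3) says that the $u_a$ commute as morphisms of local systems on $N_{\mathbb R}/N$. By the formulas for $\theta_1$ and $\theta_2$, parallel arrows of the square have the same $\nu_a$. They therefore have the same sign and receive the same correcting factor. So (Q3) is again relation 3. ∎

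**Remark 4.6.** Perverse sheaves on a closed $G$-stable subset of $X$, such as a determinantal variety, are the objects with $M_O=0$ for the orbits outside it. Singular spherical varieties that do not arise in this way are not covered by the theorem.

## Summary

We identify the stack of perverse sheaves, over any field, with an explicit stack of quiver representations whenever the conormal variety of the stratification has normal crossings outside codimension three. This extends Dupont's theorem for normal crossing divisors, and the codimension cannot be lowered. Every smooth spherical variety satisfies the condition. Taking global sections gives a quiver with relations for its perverse sheaves, generalizing the known one for smooth toric varieties.
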